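\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ai}{\mathrm{Ai}}
\newcommand{\D}{\mathbf D}
\newcommand{\Boh}{\mathcal O}
\newcommand{\TW}{F_{\mathrm{TW}}}
\newcommand{\E}{\mathcal E}
\newcommand{\X}{\mathcal X}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title{Asymptotics for the noncommutative Painlev\'e II system\\ of the Airy process}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The joint law of the Airy process $\mathcal A$ at $m$ times is governed by a noncommutative Painlev\'e II system due to Tracy and Widom. For $m=1$ the relevant solution is the Hastings--McLeod solution. For every $m$, we determine the asymptotics of this solution when the levels are of order $t$ and the times are of order $\sqrt t$, the scale on which its components remain coupled. We deduce the multi-time large gap formula
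\[
\mathbb P\big(\mathcal A(\sqrt t\,\tau_j)\le t\xi_j,\ j=1,\dots,m\big)\sim e^{\ell\zeta'(-1)}\,\mathcal D^{-1/24}\,t^{-\ell/8}\,e^{-t^3I},\qquad t\to+\infty,
\]
for all levels off finitely many transition hypersurfaces. The rate $I$, the number $\ell$ of active constraints and the determinant $\mathcal D$ come from one explicit rational function of $2m$ variables. This extends the left tail of the Tracy--Widom distribution, with its constant, to any number of times. The proof rests on the positivity of all Schlesinger transforms of the solution and on a Liouville theorem for the lattice that they form.
\end{abstract}

\section{Introduction}
The homogeneous Painlev\'e II (PII) equation $q''=sq+2q^3$ has exactly one solution with $q(s)\sim\Ai(s)$ as $s\to+\infty$. Hastings and McLeod \cite{HM} proved that it is smooth on $\R$ and that $q(s)^2\sim-s/2$ as $s\to-\infty$. It gives the Tracy--Widom distribution $\TW(s)=\exp(-\int_s^\infty(x-s)q(x)^2dx)$, whose left tail is
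\begin{equation}\label{TWtail}
\TW(-t)\sim 2^{1/24}e^{\zeta'(-1)}\,t^{-1/8}e^{-t^3/12},\qquad t\to+\infty .
\end{equation}
The constant was conjectured in \cite{TW94} and established in \cite{BBD,DIK}.

The behavior at $-\infty$ is harder to reach for matrix versions of PII. For the equation
\begin{equation}\label{RR}
\D^2\beta=4\mathbf s\beta+4\beta\mathbf s+8\beta^3
\end{equation}
of Retakh and Rubtsov \cite{RR}, where $\mathbf s$ is diagonal and $\D=\sum_j\partial/\partial s_j$, Bertola and Cafasso \cite{BC1} attached a decaying solution and a matrix analog of $\TW$ to every coupling matrix. Liu, Yao and Zhang \cite{LYZ} found Hastings--McLeod and Ablowitz--Segur type asymptotics of these solutions as the $s_j$ tend to $-\infty$ proportionally, for coupling matrices that split into blocks of size one and two. Oscillatory $2\times2$ solutions are treated in \cite{DXZ}, and connection formulas for a vector system are derived in \cite{Sin}.

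We take up the question of \cite{LYZ} for the noncommutative PII system that arises in probability, where no splitting into blocks is available. Let $\mathcal A$ be the Airy process \cite{PS,Joh}. For times $\tau_1<\dots<\tau_m$ and levels $\xi\in\R^m$ one has
\[
F(\xi;\tau):=\mathbb P\big(\mathcal A(\tau_j)\le\xi_j,\ j=1,\dots,m\big)=\det(1-K\chi),
\]
where $\chi_j$ is the indicator function of $(\xi_j,\infty)$ and
\[
K_{jk}(x,y)=\begin{cases}\int_0^\infty e^{-z(\tau_j-\tau_k)}\Ai(x+z)\Ai(y+z)\,dz,&j\ge k,\\[2pt]
-\int_{-\infty}^0 e^{-z(\tau_j-\tau_k)}\Ai(x+z)\Ai(y+z)\,dz,&j<k.\end{cases}
\]
Regard $\Ai$ as a vector with $m$ equal components, and define a column $q$, a row $p$ and a matrix $r$ by
\[
q_j=\big((1-K\chi)^{-1}\Ai\big)_j(\xi_j),\quad p_j=\big(\Ai(1-\chi K)^{-1}\big)_j(\xi_j),\quad r_{jk}=\big((1-K\chi)^{-1}K\big)_{jk}(\xi_j,\xi_k).
\]
Put $\partial_j=\partial/\partial\xi_j$ and $\D=\sum_j\partial_j$, and regard $\xi,\tau$ as diagonal matrices. Tracy and Widom \cite{TW03} proved that $\partial_j\log F=r_{jj}$ and
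\begin{equation}\label{TW}
\D^2q=\big(\xi+2pq-2[\tau,r]\big)q,\qquad \D^2p=p\big(\xi+2pq-2[\tau,r]\big),\qquad \D r=[\tau,r]-qp .
\end{equation}
Our $q$ and $p$ are the row and column sums of their matrices $q$ and $\tilde q$. Without the commutators, the first two equations are the reduction $\beta=\left(\begin{smallmatrix}0&q\\p&0\end{smallmatrix}\right)$ of \eqref{RR}.

For $m\ge2$, expansions of $F$ are known for distant times and fixed levels \cite{AvM,Wid}, and there is a Riemann--Hilbert formulation \cite{BC2}. Multi-point upper tails are studied in \cite{DDV,GH}, while the lower tail results of \cite{BCL,Zho} concern a single time. Quastel and Remenik \cite{QR} explained the leading term of \eqref{TWtail} heuristically from the KP equation, and asked about finer left tail information for more general initial data of the KPZ fixed point. We are not aware of a published analog of the Hastings--McLeod asymptotics, or of \eqref{TWtail}, for any $m\ge2$. We obtain both for all $m$.

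\section{Main results}
Write $\tau_{jk}=\tau_j-\tau_k$ and $w_{jk}=w_j-w_k$. For $a\in[0,\infty)^m$ let $A=\sum_ja_j$ and $J=\{j:a_j>0\}$. For strictly increasing $(w_j)_{j\in J}$ set
\begin{equation}\label{Phi}
\Phi(a,w)=\sum_{j\in J}a_j\big((w_j-\tau_j)^2-\xi_j\big)-A^2+2\sum_{j<k\text{ in }J}a_ja_k\frac{\tau_{jk}}{w_{jk}},\qquad
\Phi_*(\xi;\tau)=\max_a\min_w\Phi .
\end{equation}
As a function of $w$, $\Phi$ is strictly convex and has a unique minimum point. With this point, define for $\theta\in\R$
\begin{equation}\label{Y}
Y(w;\theta)=(w-\theta)^2-2A+2\sum_{k\in J}a_k\frac{\theta-\tau_k}{w-w_k},\qquad \omega(\theta)=\min_wY(w;\theta).
\end{equation}
Here the real variable $w$ runs over the \emph{central interval}, on which $(w-w_k)(\theta-\tau_k)>0$ for all $k\in J$ with $\tau_k\ne\theta$.

\begin{proposition}\label{prop:var}
The maximum in \eqref{Phi} is attained at a single point $a^*$. It is the only $a$ for which
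\begin{equation}\label{KKT}
\omega(\tau_j)=\xi_j\quad(j\in J),\qquad \omega(\tau_j)\le\xi_j\quad(j\notin J).
\end{equation}
At the corresponding point $(a^*,w^*)$, the Hessian $\Phi''$ in the variables $(a_j,w_j)_{j\in J}$ is invertible.
\end{proposition}

In the statements below $J$ and $\omega$ refer to $a^*$, and the indices in $J$ are called \emph{active}. Our first result extends the Hastings--McLeod asymptotics.

\begin{theorem}\label{thm1}
Fix $m\ge1$, $\tau_1<\dots<\tau_m$ and $\xi\in\R^m$, and evaluate $q,p,r$ at the levels $t\xi$ and the times $\sqrt t\,\tau$. Then $t^{-1}p_jq_j\to a_j^*$ as $t\to+\infty$. If all indices are active, then for $j\ne k$
\[
p_jq_j=ta_j^*+\Boh(t^{-2}),\qquad r_{jk}=\frac{q_jp_k}{\sqrt t\,w^*_{jk}}\big(1+\Boh(t^{-3/2})\big),
\]
and both $\D\log q_j$ and $-\D\log p_j$ equal $\sqrt t\,(\tau_j-w_j^*)+\Boh(t^{-1})$.
\end{theorem}

To state the large gap formula, let $\xi+s=(\xi_1+s,\dots,\xi_m+s)$ and
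\begin{equation}\label{ID}
I(\xi;\tau)=\int_0^\infty\Phi_*(\xi+s;\tau)\,ds,\qquad \mathcal D(\xi;\tau)=\big|\det\Phi''(a^*,w^*)\big|\prod_{j\in J}(a_j^*)^2 .
\end{equation}
The integrand vanishes once all levels are nonnegative, since $a=0$ then satisfies \eqref{KKT}.

\begin{theorem}\label{thm2}
Fix $m\ge1$, $\tau_1<\dots<\tau_m$ and $\xi\in\R^m$, and let $t\to+\infty$.
\begin{itemize}
\item[\rm(a)] We have $t^{-3}\log F(t\xi;\sqrt t\,\tau)\to-I(\xi;\tau)$.
\item[\rm(b)] If $\omega(\tau_j)<\xi_j$ for every $j\notin J$, then, with $\ell=|J|$,
\begin{equation}\label{main}
F(t\xi;\sqrt t\,\tau)=e^{\ell\zeta'(-1)}\,\mathcal D(\xi;\tau)^{-1/24}\;t^{-\ell/8}\,e^{-t^3I(\xi;\tau)}\,\big(1+o(1)\big).
\end{equation}
\end{itemize}
\end{theorem}

The levels excluded in (b) lie on finitely many hypersurfaces. The function $\omega$ has the following meaning.

\begin{corollary}\label{cor}
Conditionally on $\mathcal A(\sqrt t\,\tau_j)\le t\xi_j$ for all $j$, the variable $t^{-1}\mathcal A(\sqrt t\,\theta)$ tends to $\omega(\theta)$ in probability, for each $\theta\in\R$.
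\end{corollary}

For $m=1$ and $\xi=-1$ we find $a^*=\frac12$, $I=\frac1{12}$ and $\mathcal D=\frac12$, in agreement with \eqref{TWtail}. For $m=2$, $\tau=(-1,1)$ and equal negative levels, write $\xi_1=\xi_2=-(x-1)(8x^2-5x+1)$ with $x>1$. Then $w^*=(-x,x)$, $a_1^*=a_2^*=2x^2(x-1)$ and
\[
I=16\int_1^xy^3(y-1)^2(2y-1)(3y-1)(4y-3)\,dy,\qquad \mathcal D=256\,x^8(x-1)^6(3x-1)^2(4x-3).
\]
Thus $I/|\xi_1|^3$ tends to $\frac16$ as $x\to1$, which is the value for two independent constraints, and to $\frac1{12}$ as $x\to\infty$.

Let $\mathfrak h$ be the KPZ fixed point started from narrow wedges at the points $\sqrt t\,\tau_j$ with heights $t(\tau_j^2-\xi_j)$. By the variational formula of \cite{MQR}, the left side of \eqref{main} equals $\mathbb P(\mathfrak h(1,0)\le0)$. Theorem \ref{thm2} therefore supplies, for these initial data, the finer left tail information discussed in \cite{QR}. We do not treat the transition hypersurfaces beyond (a), nor the regime in which the times stay fixed as the levels tend to $-\infty$.

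\paragraph{Strategy of proof}
We do not use steepest descent. Instead we embed $F$ in a family $F_n$, $n\in\Z^m$, of Schlesinger transforms in the spirit of \cite{JM}. The Karlin--McGregor theorem \cite{KM} leads to $F_n>0$ for all $n$. The Toda equation
\[
\D^2\log F_n+\sum_jF_{n+e_j}F_{n-e_j}/F_n^2=0
\]
is then a convex elliptic equation for $\log F_n$ on $\Z^m\times\R$. As in the theory of such equations \cite{Ev}, pure second derivatives obey a maximum principle. Together with \eqref{TW}, this gives a Liouville theorem: every local scaling limit is the constant solution described by Proposition \ref{prop:var}. The necessary bounds come from blow-up arguments of the kind used in \cite{PQS}.

A linear form of the Liouville theorem then gives an expansion of $\partial_j\log F$. Its first correction turns out to be the gradient of $-\frac1{24}\log\mathcal D$, an expression suggested by the genus one free energy of the two-matrix model \cite{Ey}. All estimates are uniform as the times move apart, so the constant of integration can be read off from \eqref{TWtail}.

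Section \ref{sec:setup} constructs the lattice. Sections \ref{sec:lead} and \ref{sec:next} contain the asymptotic analysis, and Section \ref{sec:proof} completes the proofs. The appendices prove Proposition \ref{prop:var} and the sign rule behind the positivity.

\paragraph{Notations}
\begin{itemize}
\item The $e_j$ are the unit vectors of $\Z^m$, and $\epsilon_{jk}=\sgn(j-k)$.
\item A superscript $\pm j$ on a function of $n$ means evaluation at $n\pm e_j$.
\item A prime denotes $\D$, or $d/dx$ after rescaling, except that $\Phi''$ is a Hessian.
\item In a formula with a free index $j$, sums over $k$ omit $k=j$.
\end{itemize}

\section{The lattice setup}\label{sec:setup}
\subsection{A family of tau functions}
The kernel $K$ is entire. For $x,y$ bounded below, it is $\Boh(e^{-c(x+y)})$ together with its derivatives, for some $c>0$. Put $\varphi_j(x)=e^{-\tau_jx}\Ai(x)$ and $\psi_j(y)=e^{\tau_jy}\Ai(y)$. We conjugate $K$ and adjoin an index $0$:
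\[
\widehat K_{jk}=e^{\tau_ky-\tau_jx}K_{jk},\qquad \widehat K_{j0}=\varphi_j(x-y),\qquad \widehat K_{0k}=-\psi_k(y-x),\qquad \widehat K_{00}=0 .
\]
The conjugating factors cancel in all integrals below. By Lemma \ref{lem:sign}, $F>0$. With $\xi_0=0$ and $\chi_0=0$ we may therefore define
\[
R=\widehat K+\widehat K\chi(1-\widehat K\chi)^{-1}\widehat K,\qquad R_{j\alpha,k\beta}=\partial_x^\alpha\partial_y^\beta R_{jk}(\xi_j,\xi_k).
\]
These are real analytic functions of $\xi$. With $\partial_0:=-\D$ we have, for $0\le j,k,l\le m$,
\begin{equation}\label{rules}
\partial_l\log F=R_{l0,l0},\qquad
\partial_lR_{j\alpha,k\beta}=\delta_{lj}R_{j(\alpha+1),k\beta}+\delta_{lk}R_{j\alpha,k(\beta+1)}-R_{j\alpha,l0}R_{l0,k\beta}.
\end{equation}
For $l\ge1$ this is the resolvent identity, because $\partial_l\chi$ is minus the point mass at $\xi_l$. For $l=0$, translate the variables of the components $1,\dots,m$ so that $\chi$ stays fixed. Since $(\partial_x+\partial_y)\widehat K_{jk}=-\varphi_j(x)\psi_k(y)$ for $j,k\ge1$, the operator $-\D$ sends $\widehat K_{jk}$ to $(\delta_{0j}\partial_x+\delta_{0k}\partial_y)\widehat K_{jk}-\widehat K_{j0}(x,0)\widehat K_{0k}(0,y)$. The resolvent identity applies again.

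\begin{proposition}\label{prop:toda}
There are real analytic functions $F_n(\xi)\ge0$, $n\in\Z^m$, none of which vanishes identically on a line $\xi+\R$, such that $F_0=F$,
\begin{equation}\label{first}
F_{e_j}=e^{-\tau_j\xi_j}q_jF,\qquad F_{-e_j}=e^{\tau_j\xi_j}p_jF,\qquad F_{e_j-e_k}=\epsilon_{jk}e^{\tau_k\xi_k-\tau_j\xi_j}r_{jk}F,
\end{equation}
and, for $j\ne k$,
\begin{gather}
\D\partial_j\log F_n=-\frac{F_{n+e_j}F_{n-e_j}}{F_n^2},\qquad
\partial_j\partial_k\log F_n=\frac{F_{n+e_j-e_k}F_{n-e_j+e_k}}{F_n^2},\label{T1}\\
\D\log\frac{F_{n+e_k}}{F_{n+e_j}}=\epsilon_{jk}\frac{F_nF_{n+e_j+e_k}}{F_{n+e_j}F_{n+e_k}},\qquad
\partial_k\log\frac{F_{n+e_j}}{F_n}=-\epsilon_{jk}\frac{F_{n+e_k}F_{n+e_j-e_k}}{F_nF_{n+e_j}}.\label{T2}
\end{gather}
\end{proposition}

\begin{proof}
Put $n_0=-\sum_{j\ge1}n_j$ and take a large even integer $L$. We use row vectors with coordinates $(k,\beta)$, where $0\le k\le m$ and $0\le\beta<L$. For $\alpha\ge0$ let $\mathbf v_{j,\alpha}=(R_{j\alpha,k\beta})_{k,\beta}$, and let $\mathbf v_{j,-1-\beta}$ be $(-1)^\beta$ times the unit vector $(j,\beta)$. Let $[n]$ be the determinant of the vectors $\mathbf v_{j,i}$, $-L\le i<n_j$, in lexicographic order. Define $F_n=F\,[n]/[0]$. Up to a sign that does not depend on the entries of $R$, $F_n/F$ is the minor with rows $0\le\alpha<n_j$ and columns $0\le\beta<-n_k$.

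To find this sign, choose lexicographically increasing numbers $\kappa_{j,i}$ and replace $R_{j\alpha,k\beta}$ by $1/(\kappa_{j,\alpha}-\kappa_{k,-1-\beta})$. Let $\Pi$ be the monic polynomial with the zeros $\kappa_{k,-1-\beta}$. Since $L$ is even, each $\mathbf v_{j,i}$ becomes a positive multiple of $\big(\Pi(\kappa)/(\kappa-\kappa_{k,-1-\beta})\big)_{k,\beta}$ at $\kappa=\kappa_{j,i}$. By Vandermonde's formula, $[n]/[0]$ becomes positive. The sign is therefore that of the corresponding Cauchy minor. This shows that $F_n$ does not depend on $L$ and gives \eqref{first}. Lemma \ref{lem:sign} gives $F_n\ge0$.

Let $\mathsf N_l$ be the linear map $(\mathbf v\mathsf N_l)_{k\beta}=\delta_{lk}\mathbf v_{k(\beta+1)}-\mathbf v_{l0}R_{l0,k\beta}$, with coordinate $(k,L)$ read as zero. By \eqref{rules},
\[
\partial_l\mathbf v_{j,i}=\delta_{lj}\mathbf v_{j,i+1}+\mathbf v_{j,i}\mathsf N_l,\qquad \tr\mathsf N_l=-\partial_l\log F,
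\]
where for $i\ge0$ the first identity holds up to a multiple of $\mathbf v_{l,-L}$. That vector occurs in all our determinants. Hence $\partial_l$ acts on $F[n]$ by replacing the last vector of block $l$ with its successor, and $\partial_k\partial_l$, $k\neq l$, acts by doing so in both blocks.

We now use the Pl\"ucker relation $[ac][bd]=[ab][cd]+[ad][bc]$ for four vectors $a<b<c<d$. Taking $\mathbf v_{j,n_j-1},\mathbf v_{j,n_j},\mathbf v_{k,n_k-1},\mathbf v_{k,n_k}$ with $0\le j<k$ gives \eqref{T1}. Taking $\mathbf v_{0,n_0-2},\mathbf v_{0,n_0-1},\mathbf v_{j,n_j},\mathbf v_{k,n_k}$, and then $\mathbf v_{0,n_0-1},\mathbf v_{j,n_j},\mathbf v_{k,n_k-1},\mathbf v_{k,n_k}$, gives \eqref{T2}.

It remains to show that $F_n(\xi+S)\not\equiv0$. If $n_1,\dots,n_m\ge0$, then by \eqref{rules} $\pm F_n/F$ is the Wronskian in $S$ of the functions $R_{j\alpha,00}$, $\alpha<n_j$. As $S\to+\infty$ they are asymptotic to $\varphi_j^{(\alpha)}(\xi_j+S)$, because $K=\Boh(e^{-cS})$ while $\Ai(\xi_k+S)/\Ai(\xi_j+S)=e^{\Boh(\sqrt S)}$. Their orders of magnitude are distinct, so they are linearly independent analytic functions and the Wronskian is not identically zero. The case $n_1,\dots,n_m\le0$ is the same. If $n_j>0>n_k$, the first identity in \eqref{T2} at $n-e_j$ shows that $F_n\equiv0$ would force $F_{n-e_j}F_{n+e_k}\equiv0$. Induction on $\sum_{j\geq1}|n_j|$ finishes the proof.
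\end{proof}

In particular $\partial_j\partial_k\log F\ge0$ and $\D\partial_j\log F\le0$. So $r_{jj}$ increases in $\xi_k$ for $k\ne j$, decreases in $\xi_j$, and
\begin{equation}\label{FKG}
0\le r_{jj}\le(\log\TW)'(\xi_j).
\end{equation}

\subsection{The Painlev\'e system at every lattice site}
Let $\eta_{jk}=1/\tau_{jk}$. At the site $n$ define
\begin{gather*}
a_j=\frac{F_{n+e_j}F_{n-e_j}}{F_n^2},\qquad u_j=-\tau_j-\D\log\frac{F_{n+e_j}}{F_n},\qquad v_j=-\tau_j+\D\log\frac{F_{n-e_j}}{F_n},\\
M_{jk}=|\tau_{jk}|\frac{F_{n+e_k}F_{n+e_j-e_k}}{F_nF_{n+e_j}},\qquad N_{jk}=|\tau_{jk}|\frac{F_{n-e_k}F_{n-e_j+e_k}}{F_nF_{n-e_j}},
\end{gather*}
together with $A=\sum_ja_j=-\D^2\log F_n$, $\rho_{jk}=1+\eta_{jk}(u_j-u_k)$ and $\tilde\rho_{jk}=1+\eta_{jk}(v_j-v_k)$. At $n=0$,
\begin{equation}\label{dict}
a_j=p_jq_j,\qquad u_j=-q_j'/q_j,\qquad v_j=p_j'/p_j,\qquad M_{jk}=\tau_{jk}r_{jk}q_k/q_j .
\end{equation}

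\begin{proposition}\label{prop:sys}
All $F_n$ are strictly positive, and so are $a_j,M_{jk},N_{jk},\rho_{jk},\tilde\rho_{jk}$. At each site,
\begin{gather}
a_j'=a_j(v_j-u_j),\qquad a_jN_{jk}=a_kM_{kj},\label{Sa}\\
u_j'=u_j^2-\xi_j-2A+2\sum_kM_{jk},\qquad -v_j'=v_j^2-\xi_j-2A+2\sum_kN_{jk},\label{Sb}\\
\eta_{jk}M_{jk}'=\rho_{jk}M_{jk}-a_k,\qquad -\eta_{jk}N_{jk}'=\tilde\rho_{jk}N_{jk}-a_k,\label{Sc}\\
a_j(u_j+v_j)-2\sum_k\eta_{jk}M_{jk}M_{kj}=n_j .\label{Sd}
\end{gather}
Neighboring sites are related by
\begin{gather}
A^{+j}=A+u_j',\qquad A^{-j}=A-v_j',\label{La}\\
a_k^{+j}=\rho_{jk}M_{jk},\qquad a_k^{-j}=\tilde\rho_{jk}N_{jk},\qquad a_j^2\,a_k^{+j}a_k^{-j}=a_k^2\,a_j^{+k}a_j^{-k}.\label{Lb}
\end{gather}
\end{proposition}

\begin{proof}
Until positivity is known, we read all identities away from the zeros of the functions involved. Equations \eqref{Sa}, \eqref{La} and \eqref{Lb} follow from the definitions and the first identity in \eqref{T2}. The second identity says that $\eta_{jk}M_{jk}=-\partial_k\log(F_{n+e_j}/F_n)$ and $\eta_{jk}N_{jk}=\partial_k\log(F_{n-e_j}/F_n)$. Applying $\D$ gives \eqref{Sc}.

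Let $f_n=\log F_n$ and $V=\sum_l\tau_l\partial_l$, and put
\begin{align*}
\E_j(n)&=(f_{n+e_j}+f_n)''+\big(f_{n+e_j}'-f_n'\big)^2+2V(f_{n+e_j}-f_n)-\xi_j+\tau_j^2,\\
\nu_j(n)&=2V\partial_jf_n-a_j\,(f_{n+e_j}-f_{n-e_j})'.
\end{align*}
Write $V=\tau_j\D-\sum_k\tau_{jk}\partial_k$. Then \eqref{Sb} is the statement $\E_j(n)=\E_j(n-e_j)=0$, and \eqref{Sd} is the statement $\nu_j(n)=n_j$. We have three identities:
\begin{align}
\nu_j(n)'&=-a_j\big(\E_j(n)-\E_j(n-e_j)\big),\label{I1}\\
\partial_j\E_k(n)&=\nu_j(n+e_k)-\nu_j(n)-\delta_{jk},\label{I2}\\
\E_j(n+e_k)-\E_j(n)&=\big(\E_j(n)-\E_k(n)\big)'/g,\qquad g=(f_{n+e_j}-f_{n+e_k})',\quad j\ne k.\label{I3}
\end{align}
The first follows from $\partial_jf_n'=-a_j$ and $\log a_j=f_{n+e_j}-2f_n+f_{n-e_j}$. By the same two facts, the sides of \eqref{I2} differ by
\[
2a_j(f_{n+e_k}-f_{n+e_j})'-2a_j^{+k}(f_{n+e_k-e_j}-f_n)'.
\]
This is trivially zero for $j=k$. For $j\neq k$ it is zero by \eqref{T2} at $n$ and $n-e_j$. Finally, \eqref{T2} gives $f_{n+e_j+e_k}=f_{n+e_j}+f_{n+e_k}-f_n+\log|g|$, and with this both sides of \eqref{I3} equal
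\[
\big(g''+2g'(f_{n+e_j}-f_n)'+2Vg\big)/g+2(f_{n+e_k}-f_n)''.
\]

At $n=0$, \eqref{Sb} is \eqref{TW}. By \eqref{I1}, $\nu_j(0)$ is constant along $\xi+\R$, and it tends to zero at $+\infty$. So \eqref{Sd} holds at $n=0$.

Suppose that \eqref{Sb} and \eqref{Sd} hold at a site, and pass to a neighbor. There \eqref{Sd} holds by \eqref{I2}. Think of $\E_j(n)$ as attached to the edge $\{n,n+e_j\}$. The right side of \eqref{I3} is symmetric in $j,k$. Hence, if $\E$ vanishes on the two edges of a unit square that meet at its lowest corner, or at its highest corner, then it vanishes on all four. So $\E$ vanishes on one edge in each direction at the new site. By \eqref{I1} it vanishes on the other one as well. This proves \eqref{Sb} and \eqref{Sd} for all $n$.

Suppose now that $F_n>0$ everywhere. By \eqref{Sb}, the function $Q=e^{\pm\tau_j\xi_j}F_{n\pm e_j}/F_n\ge0$ satisfies $Q''\le(\xi_j+2A)Q$. A zero of $Q$ would force $Q\equiv0$ on a line, which Proposition \ref{prop:toda} excludes. By induction all $F_n$ are positive. Positivity of $\rho$ and $\tilde\rho$ follows from \eqref{T2}.
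\end{proof}

\subsection{A formula for $\partial_j\log F$}
Put $G=qp$, $\Omega=[\tau,r]$, $W=q'p-qp'$ and
\begin{equation}\label{h}
h_j=\Big(q'p'-\xi G-(\Omega-G)^2+[W,r]+[\xi,r]r+2r\Omega r\Big)_{jj}.
\end{equation}
The diagonal of $r$ drops out of this expression. It is also unchanged under conjugation by a constant diagonal matrix.

\begin{lemma}\label{lem:h}
We have $r_{jj}=h_j$. If $\xi$ is frozen to a constant in \eqref{TW}, then $h_j$ is a first integral of the resulting autonomous system.
\end{lemma}

\begin{proof}
Let $\xi'=\varepsilon\in\{0,1\}$ and $U=\xi-2r'$. Then $q''=Uq$, $p''=pU$ and $r'=\Omega-G$. Write $\equiv$ for equality of diagonals. We have
\begin{gather*}
(q'p')'\equiv\xi G'-r'G'-G'r'-[W,r'],\qquad (r'^2)'\equiv-r'G'-G'r',\\
W'=[U,G]=[\xi,\Omega]-[\xi,r']-2[r',\Omega].
\end{gather*}
Moreover $[[\xi,\Omega],r]\equiv0$, $[[\xi,r'],r]\equiv([\xi,r]r)'$ and $(r\Omega r)'-[[r',\Omega],r]=[\tau,rr'r]\equiv0$. Adding up, $h_j'=-\varepsilon p_jq_j$. For $\varepsilon=1$ this equals $r_{jj}'$, and both $h_j$ and $r_{jj}$ vanish at $+\infty$.
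\end{proof}

\section{Asymptotic analysis at leading order}\label{sec:lead}
\subsection{Rescaling and first bounds}
From now on $\tau$ is fixed and constants may depend on it. The actual times are $\Lambda\tau$, with $\Lambda>0$ arbitrary. Given a base point $(\xi^0,n^0)$ and $\mu\ge1$, let
\[
X(n,x)=(\mu^{-2}a,\ \mu^{-1}u,\ \mu^{-1}v,\ \mu^{-2}M,\ \mu^{-2}N),
\]
evaluated at the site $n^0+n$ and the levels $\xi^0+x/\mu$. We keep the same letters for the components of $X$. They satisfy \eqref{Sa}--\eqref{Lb} with the levels $\mu^{-2}\xi^0+\mu^{-3}x$, with $\mu^{-3}(n_j^0+n_j)$ on the right of \eqref{Sd}, and with the times $\tau/\lambda$, where $\lambda=\mu/\Lambda$. Thus $\eta_{jk}=\lambda/\tau_{jk}$, and the equations also make sense for $\lambda=0$.

For the times $\tau/\lambda$ we put $z_j=w_j-\tau_j/\lambda$. Then \eqref{Phi}, and \eqref{Y} at the $j$-th time, become
\begin{equation}\label{Phiz}
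\begin{aligned}
\Phi&=\sum_ja_j(z_j^2-\xi_j)-A^2+\sum_{j<k}\frac{2a_ja_k}{1+\eta_{jk}(z_j-z_k)},\\
Y_j(z)&=z^2-2A+\sum_{k\in J\setminus\{j\}}\frac{2a_k}{1+\eta_{jk}(z-z_k)}.
\end{aligned}
\end{equation}
The central interval is the one on which the denominators in $Y_j$ are positive. Proposition \ref{prop:var} remains true for $\lambda=0$, with $a_j^*=\max(-\xi_j/2,0)$ and $z^*=0$.

\begin{lemma}\label{lem:loc}
Consider a solution of \eqref{Sa}--\eqref{Sc} on $[-3,3]$ with $a,M,N\ge0$, with levels affine in $x$, and with $A,|\xi|\le C$. Then $X$ and each of its derivatives are bounded on $[-1,1]$ in terms of $C$, uniformly in $\lambda\ge0$.
\end{lemma}

\begin{proof}
The inequalities $u_j'\ge u_j^2-3C$ and $-v_j'\ge v_j^2-3C$ give $|u_j|,|v_j|\le C_1$ for $|x|\le\frac52$, since a larger value would lead to blow-up inside $[-3,3]$. Then \eqref{Sb} bounds the integral of $M_{jk}$ over $|x|\le\frac52$. If $\lambda=0$, then $M_{jk}=a_k$ and we are done. Otherwise \eqref{Sc} gives $\epsilon_{jk}M_{jk}'\ge-2C_1M_{jk}$ wherever $M_{jk}\ge C$. A large value of $M_{jk}$ would thus persist on an interval of length $\frac12$. So $M_{jk}$ is bounded on $[-2,2]$, and likewise $N_{jk}$.

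If $\lambda$ is bounded below, the equations now bound all derivatives. If $\lambda$ is small, then $\rho_{jk}\ge\frac12$, and a solution of $\eta_{jk}Z'=\rho_{jk}Z+g$ satisfies
\begin{equation}\label{stiff}
|Z(x)|\le2\sup|g|+e^{-d/(2|\eta_{jk}|)}\sup|Z|,
\end{equation}
with suprema over $[x-d,x+d]$. Apply this successively to $M_{jk}',M_{jk}'',\dots$, each of which is $\Boh(1/\lambda)$ by the previous step, and argue in the same way for $N$.
\end{proof}

\begin{lemma}\label{lem:crude}
Before rescaling, $A\le C(1+|\xi|+|n|^{2/3}+\Lambda^2)$ for all $\xi$, $n$ and $\Lambda$.
\end{lemma}

\begin{proof}
Suppose that the ratio of the two sides is unbounded along a sequence. Let $S$ maximize $(1-|S|)^2A(\xi+S)$ on $[-1,1]$, and rescale about $(\xi+S,n)$ with $\mu^2=A(\xi+S)$. At the base site we get $A(0)=1$, and $A\le4$ on intervals that exhaust $\R$. The rescaled levels and times tend to zero, as does the right side of \eqref{Sd}. By Lemma \ref{lem:loc}, a subsequence converges smoothly to a bounded function on $\R$.

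Sum \eqref{Sd} over $j\le l$. The terms with $j,k\le l$ cancel, and the other terms in the double sum have one sign. Hence $\eta_{jk}M_{jk}M_{kj}$ is uniformly bounded, and $M_{jk}M_{kj}\to0$. By \eqref{La} the $A^{\pm j}$ are bounded, so \eqref{Lb} gives
\[
\rho_{jk}M_{jk}M_{kj}=\big(M_{jk}M_{kj}\,a_k^{+j}a_j^{+k}\big)^{1/2}\to0 .
\]
The same holds with $\tilde\rho_{jk}$, because $N_{jk}N_{kj}=M_{jk}M_{kj}$. Multiply \eqref{Sd} by $u_j+v_j+2\tau_j/\lambda$ and sum over $j$. The double sum becomes $2\sum_{j<k}(\rho_{jk}+\tilde\rho_{jk})M_{jk}M_{kj}$, so in the limit $\sum_ja_j(u_j+v_j)^2=0$.

In the limit each $a_j$ is either positive or identically zero. Let $J\ne\emptyset$ index the positive ones. Since $\rho,\tilde\rho>0$ along the sequence, the limits $u_j$ and $v_j$ are both nondecreasing in $j$. Hence $u_j=-v_j=u$ is the same function for all $j\in J$, and each $a_j$ is a constant multiple of $A$. Fix $j\in J$. For $k\notin J$ we have $M_{jk}=0$ by \eqref{Sa}. For $k\in J$, the limit $M_{jk}'=(u_j-u_k)M_{jk}$ of \eqref{Sc} shows that $M_{jk}$ is constant. With $c=\sum_kM_{jk}$ we obtain
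\[
u'=u^2-2A+2c,\qquad (\sqrt A)''=2(A-c)\sqrt A .
\]
If $c=0$, then $\sqrt A$ is bounded and strictly convex on $\R$, which is impossible. If $c>0$, choose $k$ with $M_{jk}>0$, so that $M_{kj}=0$. Along the sequence, \eqref{Sc} gives $(\eta_{jk}M_{jk}M_{kj})'=a_jM_{jk}-a_kM_{kj}$. The function being differentiated is uniformly bounded, so the limit $A$ is integrable on $\R$. Then $u'\ge2c-2A$ contradicts the boundedness of $u$.
\end{proof}

\subsection{A Liouville theorem}
Fix constants $\xi\in\R^m$, $\lambda\ge0$ and $C$. Let $\X$ be the set of smooth solutions $X(n,x)$ of \eqref{Sa}--\eqref{Lb} on $\Z^m\times\R$, with zero on the right of \eqref{Sd}, such that $a,M,N\ge0$ and $A\le C$. This set is invariant under translations. By Lemma \ref{lem:loc} it is compact for locally uniform convergence.

\begin{proposition}\label{prop:Liou}
Every $X\in\X$ has $a\equiv a^*$. For active $j,k$ it has $u_j=v_j\equiv z_j^*$ and $M_{jk}=N_{jk}\equiv a_k^*/\rho_{jk}$.
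\end{proposition}

\begin{proof}
Call a nonempty closed set $\mathcal Y\subset\X$ \emph{stable} if, together with $X$, it contains the $x$-translates of $X$ and its translates by $\pm e_l$ for every $l$ with $a_l(0,0)>0$.

\emph{Step 1. If $X$ maximizes $A(0,0)$ over a stable set, then the conclusion holds at $n=0$.} Let $\bar A$ be the maximum and let $J$ be the set of $l$ with $a_l(0,\cdot)>0$. By \eqref{Sa} and \eqref{La}, at $n=0$,
\[
A''=\sum_{l\in J}a_l\Big((v_l-u_l)^2+2A-A^{+l}-A^{-l}\Big)\ge-2\bar A(\bar A-A).
\]
The function $\bar A-A\ge0$ has a double zero at $x=0$, so it vanishes identically. Equality then forces $u_l=v_l$ and $A^{\pm l}=A$ for $l\in J$. Hence $a_l$ and $z_l:=u_l=v_l$ are constant.

For $j,k\in J$, \eqref{Sc} now has constant coefficients. It has a bounded nonnegative solution only if $\rho_{jk}>0$, and then $M_{jk}=N_{jk}=a_k/\rho_{jk}$. For $j\in J$ and $k\notin J$ we have $M_{jk}=N_{jk}=0$ by \eqref{Sa}. So \eqref{Sd} says that $z$ minimizes $\Phi(a,\cdot)$ and that $Y_j'(z_j)=0$, while \eqref{Sb} says that $Y_j(z_j)=\xi_j$. These are the equalities in \eqref{KKT}.

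Let $j\notin J$ and $k\in J$. Then $M_{jk}$ is bounded away from zero, for otherwise \eqref{Sc} would drive it to negative values. Let $\langle\cdot\rangle$ be the limit of averages over $[-L,L]$ along a suitable sequence $L\to\infty$, and put $z=\langle u_j\rangle$. Divide \eqref{Sc} by $M_{jk}$ and average:
\[
1+\eta_{jk}(z-z_k)=a_k\langle1/M_{jk}\rangle\ge a_k/\langle M_{jk}\rangle>0 .
\]
Thus $z$ lies in the central interval. Averaging \eqref{Sb} gives $\xi_j\ge z^2-2A+2\sum_{k\in J}\langle M_{jk}\rangle\ge Y_j(z)$. So \eqref{KKT} holds and $a=a^*$.

\emph{Step 2.} Taking $\mathcal Y=\X$, we find that $A\le\sum_ja_j^*$ everywhere, for all $X\in\X$.

\emph{Step 3.} Fix $k$, let $b$ be the minimum of $a_k(0,0)$ over $\X$, and let $\mathcal Y$ be the set of minimizers. We show that $\mathcal Y$ is stable. Let $X\in\mathcal Y$.

If $b=0$, then $a_k(0,\cdot)\equiv0$. For $a_l>0$ we get $M_{lk}=N_{lk}=0$ from \eqref{Sa}, and then $a_k^{\pm l}=0$ from \eqref{Lb}.

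If $b>0$, put $g=\log(a_k/b)\ge0$ at $n=0$. By \eqref{La}, the arithmetic-geometric mean inequality and the last identity in \eqref{Lb},
\[
g''=\sum_{l=1}^m\big(2a_l-a_l^{+k}-a_l^{-k}\big)\le2\sum_{l=1}^ma_l\Big(1-\frac{(a_k^{+l}a_k^{-l})^{1/2}}{a_k}\Big)\le2A(1-e^{-g})\le2Cg .
\]
Since $g(0)=0$, we get $g\equiv0$. Equality forces $a_k^{\pm l}=b$ whenever $a_l>0$.

In both cases $\mathcal Y$ is stable, and Step 1 gives $b=a_k^*$. Thus $a_k\ge a_k^*$ for all $k$. With Step 2 this yields $a\equiv a^*$. Every translate of every $X\in\X$ is now a maximizer, so Step 1 gives the remaining assertions.
\end{proof}

\subsection{Uniform bound and convergence}
\begin{lemma}\label{lem:unif}
Before rescaling, $A\le C(1+|\xi|+|n|^{2/3})$, with $C$ independent of $\Lambda$.
\end{lemma}

\begin{proof}
Suppose not. Then for each integer $i\geq1$ there is $\Lambda_i$ for which $C_i=\sup_{\xi,n}A/(i+|\xi|+|n|^{2/3})$ is at least $i$. By Lemma \ref{lem:crude}, $C_i$ is finite. Rescale, with $\mu^2=A$, about a point where the ratio exceeds $C_i/2$. The rescaled levels and the right side of \eqref{Sd} tend to zero. We have $A(0,0)=1$, and $A\le2+o(1)$ on bounded sets of $(n,x)$. By Lemma \ref{lem:crude}, $\lambda$ is bounded. A subsequence therefore converges to an element of $\X$ with $\xi=0$. But $a^*=0$ for $\xi=0$, which contradicts Proposition \ref{prop:Liou}.
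\end{proof}

For the rest of the paper the levels are $t\xi$ and the times are $\sqrt t\,\tau/\lambda$, with $\xi$ bounded and $0<\lambda\le1$. We rescale about $(t\xi,0)$ with $\mu=\sqrt t$ and put $\hbar=t^{-3/2}$. The rescaled levels are $\xi+\hbar x$, and the right side of \eqref{Sd} is $\hbar n_j$. Lemmas \ref{lem:loc} and \ref{lem:unif} give the following.

\begin{proposition}\label{prop:conv}
On the box $|n|+|x|\le\hbar^{-1/2}$, $X$ and each of its $x$-derivatives are uniformly bounded. Let $t\to\infty$ along a sequence on which $(\xi,\lambda)$ converges, and recenter $X$ at arbitrary points of the box. Then a subsequence converges smoothly to a solution as in Proposition \ref{prop:Liou}, for the limiting $(\xi,\lambda)$.
\end{proposition}

\section{Asymptotic analysis beyond the leading order}\label{sec:next}
By Proposition \ref{prop:var} and the implicit function theorem, the pairs $(\xi,\lambda)\in\R^m\times[0,1]$ for which all indices are active form a relatively open set, on which $(a^*,z^*)$ is smooth. In the first three subsections $(\xi,\lambda)$ stays in a compact subset of it, with $\lambda>0$. All estimates there are uniform, except in Lemma \ref{lem:det}, where $\lambda$ is fixed.

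\subsection{Slow variation}
\begin{lemma}\label{lem:slow}
For each $i\ge1$ we have $\partial_x^iX=\Boh(\hbar^i)$ on the box $|n|+|x|\le2^{-i}\hbar^{-1/2}$.
\end{lemma}

\begin{proof}
We use induction on $i$. On the previous box, $Z=\partial_x^iX$ satisfies the linearization of \eqref{Sa}--\eqref{La} about $X$, up to errors $\Boh(\hbar^i)$. Suppose that $\hbar^{-i}|Z(n_0,x_0)|\to\infty$ along a sequence of points in the smaller box. Maximize
\[
|Z(n,x)|\exp\big(-\hbar^{1/4}(|n-n_0|+|x-x_0|)\big)
\]
over the previous box. Since $Z$ is bounded, the maximum point is within $\Boh(\hbar^{-1/4}|\log\hbar|)$ of $(n_0,x_0)$. Recenter there and divide $Z$ by its norm there. The result $(\delta a,\delta u,\delta v,\delta M,\delta N)$ is locally bounded by $1+o(1)$, and the errors tend to zero.

We may assume that $(\xi,\lambda)$ converges. By the equations, $\delta a,\delta u,\delta v$ are uniformly Lipschitz. So are $\delta M,\delta N$ if $\lambda$ has a positive limit. If $\lambda\to0$, then \eqref{stiff} shows that $\delta M_{jk}-\delta a_k$ and $\delta N_{jk}-\delta a_k$ tend to zero. In either case a subsequence converges to a bounded nonzero solution, on $\Z^m\times\R$, of the system linearized at the constant solution. In particular
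\[
\delta a_l'=a_l^*(\delta v_l-\delta u_l),\qquad \delta u_l'=\delta A^{+l}-\delta A,\qquad \delta v_l'=\delta A-\delta A^{-l}.
\]
Hence $\delta A''+\sum_la_l^*(\delta A^{+l}+\delta A^{-l}-2\delta A)=0$. The symbol of this operator vanishes only at the origin, so the bounded function $\delta A$ is constant. Then $\delta u$ and $\delta v$ do not depend on $x$. Boundedness gives $\delta u=\delta v$ and $\delta a'=0$. Since $\rho_{jk}>0$, it also gives $\delta M_{jk}=\delta N_{jk}=\delta(a_k/\rho_{jk})$. Now \eqref{Sb} and \eqref{Sd} put $(\delta a,\delta u)$ in the kernel of $\Phi''$. So the limit is zero, a contradiction.
\end{proof}

Put $c_j=\sqrt{a_j}$ and $z_j=(u_j+v_j)/2$, so that $u_j=z_j-c_j'/c_j$ and $v_j=z_j+c_j'/c_j$. Let $B$ and $E$ be the symmetric and antisymmetric parts of the matrix $(c_jM_{jk}/c_k)_{j\neq k}$, and let $\varrho_{jk}=1+\eta_{jk}(z_j-z_k)$. Then \eqref{Sa}--\eqref{Sd} are equivalent to
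\begin{equation}\label{sym}
\begin{gathered}
c_j''=(\xi_j+\hbar x+2A-z_j^2)c_j-2\sum_kB_{jk}c_k,\qquad 2a_jz_j-2\sum_k\eta_{jk}(B_{jk}^2-E_{jk}^2)=\hbar n_j,\\
\eta_{jk}B_{jk}'=\varrho_{jk}E_{jk},\qquad \eta_{jk}E_{jk}'=\varrho_{jk}B_{jk}-c_jc_k .
\end{gathered}
\end{equation}
By Lemma \ref{lem:slow}, $E=\Boh(\hbar)$, $B_{jk}=c_jc_k/\varrho_{jk}+\Boh(\hbar^2)$ and $\nabla\Phi(a,z)=(0,\hbar n)+\Boh(\hbar^2)$. The last two errors have $x$-derivatives $\Boh(\hbar^3)$. Let $\Gamma=(\Phi'')^{-1}$. For $|n|\le1$ and $x=0$ we conclude that
\begin{equation}\label{exp}
(a,z)=(a^*,z^*)+\hbar\,\Gamma(0,n)+\Boh(\hbar^2),\qquad (a,z)'=\hbar\,\D(a^*,z^*)+\Boh(\hbar^2).
\end{equation}
Here and below, $\D$ and $\partial_j$ act on the parameter $\xi$ of the variational problem.

\subsection{Expansion of $\partial_j\log F$}
In this subsection and the next we write $\tau$ for the rescaled times $\tau/\lambda$, and $w=\tau+z$. We omit the stars in \eqref{H} and wherever the constant solution is meant. For that solution let $s_{kl}=c_kc_l/w_{kl}$.

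\begin{lemma}\label{lem:rjj}
We have $r_{jj}=t^2\big(-\partial_jI+\hbar^2H_j+\Boh(\hbar^3)\big)$, where
\begin{equation}\label{H}
H_j=\sum_{l=1}^m\D c_l\,\partial_jc_l+2\sum_{k<l}\frac{\tau_{kl}}{w_{kl}}\,\D s_{kl}\,\partial_js_{kl}
\end{equation}
and the second sum runs over all pairs.
\end{lemma}

\begin{proof}
Take $n=0$ and eliminate $z$ by the second equation of \eqref{sym}. For frozen levels, what remains is a vector field on the space of $P=(c,c',B,E)$. It has the equilibrium $P_0(\xi)$ given by the constant solution. Let $\mathsf L$ be its linearization there. By \eqref{sym} and \eqref{exp},
\[
P=P_0+\hbar P_1+\Boh(\hbar^2),\qquad P_1=\big(0,\D c,0,(\tau_{kl}\sigma_{kl})\big),\qquad \sigma_{kl}=\D s_{kl}/w_{kl},
\]
and $\mathsf LP_1=\D P_0$.

We first solve $\mathsf LZ=P_1$. Write $\delta$ for the differential in the direction $Z$. The equations are $\delta c'=0$, $\delta E=0$,
\[
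\delta\Big((\xi_l+2A-z_l^2)c_l-2\sum_{k\neq l}B_{lk}c_k\Big)=\D c_l,\qquad \delta(\varrho_{lk}B_{lk}-c_lc_k)=\sigma_{lk}.
\]
The last one gives $\delta B_{lk}=\delta(c_lc_k/\varrho_{lk})+\sigma_{lk}/\varrho_{lk}$, where $1/\varrho_{lk}=\tau_{lk}/w_{lk}$. Inserting this in the previous equation and in the definition of $z$, we get
\[
\delta\Phi_{a_l}=-\frac1{c_l}\Big(\D c_l+2\sum_{k\ne l}\frac{\tau_{lk}}{w_{lk}}\sigma_{lk}c_k\Big),\qquad \delta\Phi_{w_l}=4\sum_{k\ne l}\frac{\tau_{lk}}{w_{lk}}s_{lk}\sigma_{lk}.
\]
The same elimination shows that $\mathsf L$ is invertible, since $\Phi''$ is. The matrix $\Gamma$ is symmetric and $\partial_j(a,w)=\Gamma(e_j,0)$. Using $\partial_j(c_lc_k)-s_{lk}\partial_jw_{lk}=w_{lk}\partial_js_{lk}$, we find
\begin{equation}\label{da}
da_j(Z)=\sum_l\big(\partial_ja_l\,\delta\Phi_{a_l}+\partial_jw_l\,\delta\Phi_{w_l}\big)=-2H_j .
\end{equation}

By Lemma \ref{lem:h} and a diagonal conjugation, $r_{jj}=t^2h_j(P,\xi)$. Here \eqref{h} is evaluated at $q_l=p_l=c_l$, $q_l'=c_l'-z_lc_l$, $p_l'=c_l'+z_lc_l$, $\Omega=B+E$ and $r_{kl}=\eta_{kl}\Omega_{kl}$. This function is smooth up to $\lambda=0$. It is a first integral of the vector field, whose trajectories lift to solutions of the frozen system \eqref{TW} by \eqref{dict}. Differentiating this property once at $P_0$ gives $dh_j=0$, because $\mathsf L$ is invertible. Differentiating it twice shows that the Hessian $\mathsf H$ of $h_j$ satisfies $\mathsf H(\cdot,\mathsf L\,\cdot)=-\mathsf H(\mathsf L\,\cdot,\cdot)$.

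By \eqref{h}, adding $S$ to all levels at fixed $P$ changes $h_j$ by $-Sa_j$. Applying $\D$ to $dh_j(P_0(\xi),\xi)=0$ therefore gives $\mathsf H(\D P_0,\cdot)=da_j$. With \eqref{da},
\[
\mathsf H(P_1,P_1)=\mathsf H(P_1,\mathsf LZ)=-\mathsf H(\D P_0,Z)=2H_j .
\]
Taylor's formula yields $h_j(P,\xi)=h_j(P_0,\xi)+\hbar^2H_j+\Boh(\hbar^3)$. In particular the $\xi$-gradient of $t^{-3}\log F$ converges locally uniformly. Its limit $(h_j(P_0,\xi))_j$ must be $-\nabla I$ by Theorem \ref{thm2}(a), whose proof uses only Sections \ref{sec:setup} and \ref{sec:lead}.
\end{proof}

\subsection{Integration of the correction term}
\begin{lemma}\label{lem:det}
We have $H_j=-\frac1{24}\partial_j\log\mathcal D$.
\end{lemma}

\begin{proof}
Put $\Theta_{jk}=a_ja_k\tau_{jk}/w_{jk}^3$, $\alpha_j=\D\log a_j$ and $\alpha_{jk}=\D\log|w_{jk}|$. At the critical point $\Phi_{a_ja_j}=-2$ and $\Phi_{a_jw_j}=0$. For $j\ne k$,
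\[
\Phi_{a_ja_k}=\frac{2\tau_{jk}}{w_{jk}}-2,\qquad \Phi_{w_ja_k}=-\frac{2\tau_{jk}a_j}{w_{jk}^2},\qquad \Phi_{w_jw_k}=-4\Theta_{jk},\qquad \Phi_{w_jw_j}=2a_j+4\sum_k\Theta_{jk}.
\]
The corresponding entries of the inverse are
\begin{equation}\label{Gamma}
\Gamma_{a_ja_k}=-\D\frac{a_ja_k}{w_{jk}^2},\qquad \Gamma_{w_ja_k}=\D\frac{a_k}{w_{jk}},\qquad \Gamma_{w_jw_k}=-\alpha_{jk},\qquad \Gamma_{w_jw_j}=-\alpha_j .
\end{equation}
Indeed, \eqref{T1} gives the exact identity $\partial_ka_j=-\D(\eta_{jk}^2M_{jk}M_{kj})$. Its limit in the sense of distributions is the first formula. The other three are the terms of order $\hbar$, computed from \eqref{exp}, in the exact identities
\[
a_k^{+j}-a_k=\eta_{jk}M_{jk}',\qquad u_j^{+k}-u_j=-(\log\rho_{jk})',\qquad v_j^{+j}-v_j=-(\log a_j)'.
\]
These follow from \eqref{Sc} and \eqref{Lb}, from \eqref{T2}, and from $v_j^{+j}=u_j$, respectively.

Let $\delta=\partial_i$, $\beta_j=\delta\log a_j$ and $\beta_{jk}=\delta\log|w_{jk}|$. Put $\gamma_{jk}=\alpha_j+\alpha_k-2\alpha_{jk}$. From $\delta\log|\det\Phi''|=\tr(\Gamma\,\delta\Phi'')$ we get
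\begin{align*}
\delta\log\mathcal D=\sum_j(2-2a_j\alpha_j)\beta_j+4\sum_{j<k}\Theta_{jk}\Big(&\gamma_{jk}\beta_{jk}-\gamma_{jk}(\beta_j+\beta_k-3\beta_{jk})\\
&-(\alpha_k-\alpha_{jk})(\beta_j-2\beta_{jk})-(\alpha_j-\alpha_{jk})(\beta_k-2\beta_{jk})\Big).
\end{align*}
On the other hand, \eqref{H} reads
\[
24H_i=6\sum_ja_j\alpha_j\beta_j+12\sum_{j<k}\Theta_{jk}\gamma_{jk}(\beta_j+\beta_k-2\beta_{jk}).
\]
In the sum of these two expressions the $\beta_{jk}$ cancel, and the coefficient of $\beta_j$ is
\[
2+4a_j\alpha_j+4\sum_k\Theta_{jk}(2\alpha_j+\alpha_k-3\alpha_{jk})=2-2(\Phi''\Gamma)_{w_jw_j}=0 .\qedhere
\]
\end{proof}

\subsection{Inactive constraints}
Let $\lambda=1$. For a set $J'$ of indices, let $F^{J'}$ be the probability $F(t\xi;\sqrt t\,\tau)$ with only the constraints in $J'$ retained.

\begin{lemma}\label{lem:inact}
If $j\notin J$ and $\omega(\tau_j)<\xi_j$, then $F^{J\cup\{j\}}/F^J\to1$.
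\end{lemma}

\begin{proof}
By \eqref{KKT}, discarding inactive indices does not change $a^*$. So we may assume that $j$ is the only one. We claim that $a_j(0,0)=\Boh(\hbar^i)$ for every $i$.

If not, maximize $a_j(0,x)e^{-\hbar^{1/4}|x|}$ over $|x|\le\hbar^{-1/2}$, recenter at the maximum point, and apply Proposition \ref{prop:conv}. In the limit, the functions $\phi=\exp(-\int_0^xu_j)$ and $\tilde\phi=\exp\int_0^xv_j$ satisfy $\phi\tilde\phi\le1$ on $\R$. With $\phi_k=M_{jk}\phi$, equations \eqref{Sb} and \eqref{Sc} become
\[
\phi''=(\xi_j+2A)\phi-2\sum_{k\in J}\phi_k,\qquad \eta_{jk}\phi_k'=(1-\eta_{jk}z_k)\phi_k-a_k\phi .
\]
This system has constant coefficients and order $|J|+2$. Each root of $Y_j(z)=\xi_j$ gives a solution $\phi=e^{-zx}$, $\phi_k=a_k\phi/(1+\eta_{jk}(z-z_k))$. There are $|J|+2$ distinct real roots: two simple roots $z_\pm$ in the central interval, and one in each of the other intervals cut out by the poles (see Appendix \ref{app:var}).

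Since $\phi$ and all $\phi_k$ are nonnegative on $\R$, the largest and the smallest root that occur in $\phi$ lie in the central interval. So $\phi$ is a nonnegative combination of $e^{-z_\pm x}$. Likewise $\tilde\phi$ is a nonnegative combination of $e^{z_\pm x}$. As $\phi\tilde\phi$ is bounded, $u_j=v_j\equiv z$ for one $z\in\{z_+,z_-\}$. But \eqref{Sd}, divided by $a_j$ before the limit, reads $u_j+v_j=2\sum_k\eta_{jk}M_{jk}N_{jk}/a_k$. In the limit this says $Y_j'(z)=0$, a contradiction. The claim follows.

After the conjugation that makes $q_l=p_l=c_l$, the quantities $q_j,q_j',p_j,p_j'$, $r_{jk}=\eta_{jk}c_jM_{jk}/c_k$ and $r_{kj}=\eta_{kj}c_jN_{jk}/c_k$ are all $\Boh(c_j)$. By \eqref{h}, $r_{jj}=\Boh(t^2a_j)=\Boh(t^{-2})$. Integrate $r_{jj}$ in the $j$-th level from $t\xi_j$ to $\infty$. Using its monotonicity up to the level $t$ and \eqref{FKG} beyond, we get $0\le\log(F^J/F^{J\cup\{j\}})\le\Boh(t^{-1})-\log\TW(t)\to0$.
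\end{proof}

\section{Proofs of Theorems \ref{thm1} and \ref{thm2}}\label{sec:proof}
\paragraph{Asymptotics of the solution}
Take $\lambda=1$. The first assertion of Theorem \ref{thm1} follows from Propositions \ref{prop:conv} and \ref{prop:Liou}. If all indices are active, \eqref{sym} and \eqref{exp} at $n=0$ give $a=a^*+\Boh(\hbar^2)$, $u,v=z^*+\Boh(\hbar)$ and $M_{jk}=a_k\tau_{jk}/w_{jk}^*+\Boh(\hbar)$. By \eqref{dict} these are the remaining assertions.

\paragraph{The rate}
Choose $S>0$ with $\xi_j+S\ge1$ for all $j$. By \eqref{FKG}, $\log F$ and $t\,\D\log F$ tend to zero at the levels $t(\xi+S)$. We apply Taylor's formula with $\D^2\log F=-pq$. Lemma \ref{lem:unif}, Theorem \ref{thm1} and dominated convergence give
\[
t^{-3}\log F(t\xi;\sqrt t\,\tau)\to-\int_0^Ss\sum_ja_j^*(\xi+s)\,ds .
\]
The function $\Phi_*$ is convex in $\xi$, and its gradient is $-a^*$ because the maximizer is unique. Integration by parts gives Theorem \ref{thm2}(a).

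\paragraph{The constant}
Suppose first that all indices are active. Under $(\xi,\tau)\mapsto(t\xi,\sqrt t\,\tau)$, the quantities $a^*,w^*,I,\mathcal D$ are multiplied by $t,\sqrt t,t^3,t^{3m}$. With
\[
\mathcal R=\log F+I+\tfrac1{24}\log\mathcal D,
\]
we must therefore prove that $\mathcal R(t\xi;\sqrt t\,\tau)\to m\zeta'(-1)$.

For $\lambda\in[0,1]$ let $\xi(\lambda)$ be the levels for which the given vector $a^*$ is the maximizer at the times $\tau/\lambda$. By \eqref{KKT} and \eqref{Phiz} this is a smooth curve, with $\xi(1)=\xi$ and $\xi(0)=-2a^*$. Fix a large $t_0$. Keep the times $\sqrt t\,\tau$ fixed and move the levels along
\[
s\mapsto s\,\xi\big(\sqrt{s/t}\big),\qquad t_0\le s\le t .
\]
This path has bounded speed. At the point with parameter $s$, Section \ref{sec:next} applies with $s$ in place of $t$ and with $\lambda=\sqrt{s/t}$. Lemmas \ref{lem:rjj} and \ref{lem:det} give $\partial_j\mathcal R=\Boh(s^{-5/2})$ there, uniformly in $t$. Hence
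\begin{equation}\label{path}
\mathcal R(t\xi;\sqrt t\,\tau)=\mathcal R\big(t_0\,\xi(\sqrt{t_0/t});\sqrt t\,\tau\big)+\Boh(t_0^{-3/2}).
\end{equation}

Let $t\to\infty$ on the right, and put $b_j=2t_0a_j^*$. The off-diagonal blocks of $K$ tend to zero under the bound $Ce^{-c(x+y)}$, so $F\to\prod_j\TW(-b_j)$. By \eqref{Phiz}, $\mathcal D\to\prod_j(b_j^3/2)$. Also, as $\lambda\to0$,
\[
\Phi_*(\xi;\tau/\lambda)=\tfrac14\sum_j\min(\xi_j,0)^2+\Boh(\lambda^2)
\]
locally uniformly in $\xi$. For the upper bound take $z=0$. For the lower bound take $a_j=\max(-\xi_j/2,0)$ and use $1/\varrho\ge2-\varrho$. Thus $I\to\sum_jb_j^3/12$. The first term on the right of \eqref{path} therefore tends to
\[
\sum_j\Big(\log\TW(-b_j)+\frac{b_j^3}{12}+\frac1{24}\log\frac{b_j^3}2\Big).
\]
By \eqref{TWtail} this tends to $m\zeta'(-1)$ as $t_0\to\infty$, as required.

In general, $\partial_j\partial_k\log F\ge0$ gives
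\[
1\ge F/F^J\ge\prod_{j\notin J}F^{J\cup\{j\}}/F^J .
\]
By Lemma \ref{lem:inact}, $F\sim F^J$. All indices are active for $F^J$, with the same $a^*$ and $\mathcal D$, and the two rates agree by part (a). This proves Theorem \ref{thm2}(b).\qed

\begin{proof}[Proof of Corollary \ref{cor}]
Let $\varepsilon>0$. If $\theta$ is an active time, the bound $\mathcal A(\sqrt t\,\theta)\le t(\omega(\theta)+\varepsilon)$ is implied by the conditioning. Otherwise, by Lemma \ref{lem:inact}, it has probability tending to one given the active constraints. The other constraints only increase this probability, since $\partial_j\partial_k\log F\ge0$.

Imposing the level $\omega(\theta)-\varepsilon$ at the time $\theta$ does not decrease the integrand in \eqref{ID}. It strictly increases it at $s=0$. For an active time this follows from $\nabla\Phi_*=-a^*$, and otherwise it holds because $a^*$ then violates \eqref{KKT}. So $I$ strictly increases, and Theorem \ref{thm2}(a) gives the lower bound.
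\end{proof}

\appendix
\section{The variational problem}\label{app:var}
\begin{proof}[Proof of Proposition \ref{prop:var}]
Fix $a$, let $w$ minimize $\Phi(a,\cdot)$, and put $\mathcal G(a)=\Phi(a,w)$. Write $Y_j=Y(\cdot;\tau_j)$, with primes now denoting $d/dw$. Then $\Phi_{a_j}=Y_j(w_j)-\xi_j$ and $\Phi_{w_j}=a_jY_j'(w_j)=0$ for $j\in J$. Since $Y$ is strictly convex on the central interval, $Y_j(w_j)=\omega(\tau_j)$. We have $Y(w;\theta)=\theta^2+g(w)-2\theta f(w)$, where
\[
f(w)=w-\sum_{k\in J}\frac{a_k}{w-w_k},\qquad g(w)=w^2-2A-2\sum_{k\in J}\frac{a_k\tau_k}{w-w_k}.
\]

\emph{Invertibility of $\Phi''$.} The poles of $Y(\cdot;\theta)$ to the left of the central interval have positive residues, and those to the right have negative residues. So $Y$ takes every real value on each of the other intervals cut out by the poles. For real $y$, the equation $Y=y$ thus has at most two nonreal roots, counted with multiplicity.

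The $2|J|$ zeros of $f'$ are nonreal. If $g'$ vanished at such a zero $e$, we could choose a real $\theta$ with $Y(e;\theta)$ real, because $f(e)\notin\R$. Then $e$ and $\bar e$ would be double roots, which is impossible. So $f'$ and $g'$ have no common zero.

Let $(\delta a,\delta w)$ be in the kernel of $\Phi''$. Then $\delta Y_j(w_j)=0$ and $\delta Y_j'(w_j)+Y_j''(w_j)\delta w_j=0$. These relations show that the rational function
\[
f'\,\delta g-g'\,\delta f=f'\,\delta Y_j-Y_j'\,\delta f
\]
is regular at each $w_j$. It also vanishes at infinity, so it is zero. Hence $\delta f$ vanishes at the $2|J|$ zeros of $f'$, with multiplicity. Its numerator has degree at most $2|J|-1$. So $\delta f=0$, that is, $\delta a=\delta w=0$.

\emph{Concavity.} On an open face $(0,\infty)^J$, the Hessian of $\mathcal G$ is a Schur complement of $\Phi''$, so it is invertible. This holds for all times $\tau/\lambda$. By \eqref{Phiz} the Hessian tends to $-2$ times the identity as $\lambda\to0$. It is therefore negative definite.

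The function $\mathcal G$ is continuous on $[0,\infty)^m$. Upper semicontinuity follows by extending a minimizing $w$ to all indices. Lower semicontinuity follows by dropping the nonnegative terms that involve the small $a_j$. Hence $\mathcal G$ is concave. The choice $w=2\tau$ gives $\mathcal G\le CA-A^2/2$, so a maximizer exists. It is unique, because the open segment between two maximizers would lie in one open face.

\emph{Characterization.} For $j\in J$ we have $\partial\mathcal G/\partial a_j=\omega(\tau_j)-\xi_j$. For $j\notin J$, giving $a_j$ a small value $\varepsilon$ adds $\varepsilon(Y_j(w_j)-\xi_j)-\varepsilon^2$ to $\Phi$ and moves the minimizing $w_k$, $k\in J$, by $o(1)$. So the one-sided derivative is again $\omega(\tau_j)-\xi_j$, and the maximizer satisfies \eqref{KKT}.

Conversely, suppose that \eqref{KKT} holds. Extend $w$ to $j\notin J$ by the minimum points of the $Y_j$. The extended sequence is strictly increasing, because $f'>0$ on $\R$. Using it as a trial point shows that the derivative of $\mathcal G$ in any admissible direction $d$ is at most $\sum_jd_j(\omega(\tau_j)-\xi_j)\le0$. By concavity, $a$ is the maximizer.
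\end{proof}

\section{Signs of the minors}\label{app:sign}
\begin{lemma}\label{lem:sign}
We have $F>0$ on $\R^m$. Let $n_0+\dots+n_m=0$ and let the numbers $\kappa_{j,i}$ increase lexicographically. The minor $\det(R_{j\alpha,k\beta})$ with rows $0\le\alpha<n_j$ and columns $0\le\beta<-n_k$ is either zero or has the sign of $\det\big(1/(\kappa_{j,\alpha}-\kappa_{k,-1-\beta})\big)$.
\end{lemma}

\begin{proof}
It suffices to prove the sign rule where $F>0$. It then gives $\partial_j\partial_k\log F=-R_{j0,k0}R_{k0,j0}\ge0$ there, and hence $F\ge\prod_j\TW(\xi_j)$. So the set $\{F>0\}$ is both open and closed.

\emph{Approximation.} We use nonintersecting Ferrari--Spohn diffusions, as in \cite{FS}. Let $-b_1>-b_2>\cdots$ be the zeros of $\Ai$. Let $\mathcal H$ be the operator $-d^2/dx^2+x$ on $(-b_N,\infty)$ with a Dirichlet condition. Its eigenvalues are $E_i=b_i-b_N$. Its normalized eigenfunctions are $\gamma_i\Ai(x-E_i)$ with $\gamma_i=|\Ai'(-b_i)|^{-1}$, and $\gamma_i^2\sim b_{i+1}-b_i\to0$. For $j,k\ge1$ replace $\widehat K_{jk}$ by
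\[
\sum_{i\le N}\gamma_i^2\varphi_j(x-E_i)\psi_k(y-E_i)-\mathbf 1_{j<k}\,e^{\tau_ky-\tau_jx}\,e^{-(\tau_k-\tau_j)\mathcal H}(x,y),
\]
and call the resulting resolvent kernel $R^N$. After expanding the heat kernel in eigenfunctions and removing the conjugation, these are Riemann sums for $K_{jk}$. They converge under a bound $Ce^{-c(x+y)}$, since $|\Ai(x)|\le C_ce^{-cx}$ on $\R$ for every $c>0$. Hence $R^N\to R$, locally uniformly in the complex variables of index $0$.

Represent the rows and columns of index $j\ge1$ by distinct points above $\xi_j$, and those of index $0$ by $E_{N+1},E_{N+2},\dots$, in increasing order of $\alpha$ or $\beta$. The minor in the lemma is a limit of minors of $R^N$ at these points, divided by positive Vandermonde factors. It is enough to find the sign of the latter minors.

\emph{Paths.} Consider Feynman--Kac paths for $e^{-\theta\mathcal H}$, killed if they pass above $\xi_j$ at the time $\tau_j$. A row of index $j\ge1$ is a source at the time $\tau_j$, and a column is a sink. Let $o_i$ be a source before $\tau_1$ and $o_i'$ a sink after $\tau_m$, both weighted by the $i$-th eigenfunction. A row of index $0$ at $E_i$ is the source $o_i$, and such a column is the sink $o_i'$.

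Let $Z$ denote the total weight of paths from a source to a sink, and put $\mathsf G=(Z(o_i,o_{i'}'))_{i,i'\le N}$. Up to a positive factor, $\det\mathsf G$ is the approximating Fredholm determinant, so it is positive for large $N$. Summing the Neumann series of the heat kernel part imposes the killing, by inclusion and exclusion. The formula for a finite rank perturbation then gives
\[
-R^N=Z-Z(\cdot,o')\,\mathsf G^{-1}Z(o,\cdot).
\]
This holds up to positive row and column factors, and up to a factor $-1$ for each column of index $0$. By Cauchy's product formula, moving the $\kappa$'s of these columns from the far left to the far right changes the sign of the Cauchy determinant by the same factors. After this move, we must show that $\det Z$, taken over the given sources and sinks together with $o_i,o_i'$ for $i\le N$, is zero or has the sign of $\det\big(1/(\kappa_{\rm sink}-\kappa_{\rm source})\big)$.

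Place $o_1,\dots,o_N$ to the left of all the $\kappa$'s and $o_N',\dots,o_1'$ to the right. By the product formula, including them does not change the sign of the last determinant.

By the Karlin--McGregor theorem \cite{KM}, only nonintersecting families contribute to $\det Z$. The eigenfunctions at each end combine into a Slater determinant of the lowest ones. This is the ground state in the Weyl chamber, so it has one sign on increasing points. The sign is positive, because $\Ai(x-E_{i+1})/\Ai(x-E_i)\to\infty$ as $x\to\infty$. So we may assign the eigenfunctions to the paths from bottom to top.

In the order of the $\kappa$'s, each source now starts a path above all the others, and each sink absorbs the highest path. Hence only one permutation contributes: each sink is matched with the most recent unmatched source. The Cauchy determinant has the sign of this permutation. To see this, let the $\kappa$ of a source approach that of a sink which immediately follows it. Their entry tends to $+\infty$ and dominates, so we can delete the pair and use induction.
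\end{proof}

\end{document}
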